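\documentclass[reqno,onecolumn,letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\f}{\mathcal{F}}
\newcommand{\base}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\umat}[2]{\mathcal{U}_{#1}^{#2}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Parametric complexity of uniform and graphic matroids: new lower bounds for $k$-sets and spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many bases of a matroid can become optimal when the costs of its
elements depend linearly on a parameter. For uniform matroids this is the planar
$k$-set problem, and for graphic matroids it is the parametric minimum spanning
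tree problem. Let $\eps(n)=2^{-7\sqrt{\log\log n}}$. We construct sets of $n$
points with $n^{1+\eps(n)}$ halving lines, and graphs with $n$ vertices and $m$
edges whose minimum spanning tree changes $m\,n^{\eps(n)}$ times. For sparse
graphs the bound is attained already by series-parallel graphs. The factor
$n^{\eps(n)}$ equals $\exp((\log n)^{1-o(1)})$. It replaces the factor
$\exp(\Omega(\sqrt{\log n}))$ in T\'oth's bound for halving lines and the factor
$\Omega(\log n)$ in Eppstein's bound for spanning trees. Both results come from
one recursive construction.
\end{abstract}

\maketitle

\section{Introduction}

Let $\f$ be a family of subsets of a finite set $E$, and let every element
$e\in E$ have a cost $w_e(\lambda)=c_e+\lambda a_e$ that depends on a real
parameter $\lambda$. The optimal value
\begin{equation}\label{eq:value}
 z(\lambda)=\min_{S\in\f}\ \sum_{e\in S}w_e(\lambda)
\end{equation}
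is a concave piecewise linear function. The number of its linear pieces is the
\emph{parametric complexity} of the instance, and the points where $z$ is not
differentiable are its \emph{breakpoints}. With $r$ parameters one counts the
full-dimensional regions of linearity in the same way. We refer to \cite{NRTW}
for a survey.

This quantity is central to the work of Lendl, \'Custi\'c and Punnen \cite{LCP} on
the combinatorial optimization problem with interaction costs (COPIC). There one
chooses a solution from each of two families and pays a bilinear cost. If the
interaction matrix has rank $r$, then fixing one solution leaves a linear problem
with $r$ parameters for the other. Their algorithm for two constrained families
therefore lists one optimal solution for each region of linearity. They apply it
to bases of matroids, and point to the conjecture that the known upper bounds on
the number of regions can be improved in this case.
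\medskip

For one parameter and arbitrary matroids the worst case is known. Dey \cite{Dey}
proved the upper bound $O(nk^{1/3})$ for matroids of rank $k$ on $n$ elements, and
Eppstein \cite{Epp98} constructed matroids that attain it. His construction does
not apply to uniform or graphic matroids, the two basic examples in \cite{LCP}.
Each of them leads to an old problem.

For the uniform matroid $\umat{n}{k}$, whose bases are the $k$-element subsets,
represent the element $e$ by the point $(a_e,c_e)$. An optimal basis for a generic
$\lambda$ is then a \emph{$k$-set}, that is, a set of $k$ points that a line
strictly separates from the others. For $n=2k$ points in general position, the
breakpoints correspond to \emph{halving lines}, which pass through two points and
have $k-1$ points on each side. The study of these numbers goes back to Lov\'asz
\cite{Lov} and to Erd\H{o}s, Lov\'asz, Simmons and Straus \cite{ELSS}, who found
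sets with $\Omega(n\log n)$ halving lines. T\'oth \cite{Toth} raised the lower
bound to $ne^{\Omega(\sqrt{\log n})}$, and Nivasch \cite{Niv} improved the
constant in the exponent.

For the graphic matroid $\M(G)$ we obtain the parametric minimum spanning tree
problem, whose complexity was first bounded by Gusfield \cite{Gus}. For graphs
with $n$ vertices and $m$ edges, Eppstein proved the lower bound
$\Omega(m\alpha(n))$ in \cite{Epp98} and $\Omega(m\log n)$ in \cite{Epp23}. To our
knowledge these are the strongest earlier lower bounds for the two problems.
\medskip

In this paper we improve both of them. All logarithms are binary, and
\[
 \eps(n)=2^{-7\sqrt{\log\log n}} .
\]
For every fixed $\delta>0$, the factor $n^{\eps(n)}$ eventually exceeds
$\exp((\log n)^{1-\delta})$. Table~\ref{tab:summary} lists the results. Since
$\eps(n)\to0$, they do not refute the conjecture of \cite{ELSS} that the number of
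halving lines is at most $n^{1+o(1)}$.

\begin{table}[h]
\begin{tabular}{l l l l}
\toprule
 & earlier lower bound & new lower bound & Dey's upper bound\\
\midrule
halving lines & $ne^{\Omega(\sqrt{\log n})}$ \cite{Toth,Niv} & $n^{1+\eps(n)}$ & $O(n^{4/3})$\\
$k$-sets & $ne^{\Omega(\sqrt{\log k})}$ \cite{Toth} & $n\,k^{\eps(k)}$ & $O(nk^{1/3})$\\
spanning trees & $\Omega(m\log n)$ \cite{Epp23} & $m\,n^{\eps(n)}$ & $O(mn^{1/3})$\\
\bottomrule
\end{tabular}
\smallskip
\caption{Summary of the bounds (Theorems~\ref{thm:uniform} and~\ref{thm:graphic})}
\label{tab:summary}
\end{table}

Our starting point is the doubling step of T\'oth \cite{Toth}, which we use in
dual form. Consider an arrangement of lines with many vertices on one level.
Replace every line by $k$ parallel copies, so that each vertex becomes a row of
$k$ teeth, and cut each row by one additional line. The ratio of vertices to lines
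nearly doubles if the additional lines are few compared with the copies. With one
additional line per vertex, $k$ must be at least the current ratio. This is the
source of the square root in T\'oth's bound.

We make one additional line serve many vertices. For this we replace each vertex
by a sheared integer grid. As in Erd\H{o}s's example for point-line incidences
(see \cite{ST}), a grid is covered by few lines in every rational direction of
small height. Two difficulties arise. The shared lines must not disturb the level
at other vertices, and each grid increases the heights of the directions that
earlier grids have to accommodate. We resolve the first with shifted copies of the
arrangement itself, and the second with a recursion of depth about
$\sqrt{\log\log n}$.
\medskip

The paper is organized as follows. Section~\ref{sec:devices} introduces a common
language for levels of arrangements and for series-parallel networks.
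Section~\ref{sec:operations} describes the doubling step and the grid step, and
Section~\ref{sec:recursion} combines them. The bounds for uniform and graphic
matroids are derived in Section~\ref{sec:matroids}. Some open questions are
collected in Section~\ref{sec:conclusion}.

\section{Devices}\label{sec:devices}

We work in the plane with coordinates $(\lambda,y)$. A \emph{form} is a function
$h(\lambda,y)=\kappa\,(y-w(\lambda))$, where $\kappa>0$ and $w$ is affine. Thus
$h(p)>0$ if and only if the line $y=w(\lambda)$ passes below the point $p$. Forms
are closed under adding constants and under nontrivial nonnegative linear
combinations.

\begin{definition}
A \emph{device} is a finite list of forms, with repetitions allowed, together with
a Boolean function $\Phi$ that has one variable for each entry of the list. Its
\emph{size} is the length of the list. We consider two kinds of devices.
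\begin{itemize}
\item In a \emph{threshold device}, $\Phi=1$ if and only if at least $\theta$
variables equal $1$, for a given integer $\theta$.
\item In a \emph{formula device}, $\Phi$ is given by a formula in $\wedge$ and
$\vee$ in which every variable occurs exactly once.
\end{itemize}
Given a point $p$, set the variables of the forms that are positive at $p$ to $1$,
and those of the forms that are negative at $p$ to $0$. The point $p$ is
\emph{critical} if at least one variable remains and $\Phi$ becomes the
disjunction of all remaining variables.
\end{definition}

In a threshold device, $p$ is critical if and only if some form vanishes at $p$
and exactly $\theta-1$ forms are positive there. Threshold devices will give
instances for uniform matroids, and formula devices for graphic matroids. Until
the end of Section~\ref{sec:recursion} we fix one of the two kinds. All statements
hold for either choice.

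\subsection{Guides and crosses}

A \emph{site} is a point $p$ together with two forms $u_p,v_p$ that vanish at $p$
and have different zero lines. These two forms are an affine coordinate system of
the plane. A \emph{site set} is a nonempty finite set of sites at distinct points.
A \emph{direction} is a pair $(a,b)\ne(0,0)$ of nonnegative integers, and its
\emph{height} is $a+b$. We also write it as $au+bv$.

\begin{definition}
Let $P$ be a site set.
\begin{itemize}
\item An \emph{$(a,b)$-guide} for $P$ is a device for which every $p\in P$ is
critical and exactly one entry of the list vanishes at $p$, namely $au_p+bv_p$.
\item A \emph{cross} for $P$ is a device with red and blue entries for which every
$p\in P$ is critical and exactly two entries vanish at $p$, namely a red entry
$u_p$ and a blue entry $v_p$.
\end{itemize}
Let $\chi(P)$ be the minimum size of a cross for $P$, divided by $|P|$. Let
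$\gamma(P,H)$ be the maximum, over all directions of height at most $H$, of the
minimum size of a guide for $P$ in that direction, divided by $|P|$. A minimum
over an empty set is $\infty$.
\end{definition}

Our aim is a site set with very small $\chi(P)$. Guides will supply the additional
lines of the doubling step. Note that $\gamma(P,H)$ is nondecreasing in $H$.

\begin{lemma}\label{lem:twoguides}
$\chi(P)\le2\gamma(P,1)$.
\end{lemma}
\begin{proof}
Take a $(1,0)$-guide and a $(0,1)$-guide, color the first red and the second blue,
and join their lists. For formula devices use the disjunction of the two formulas.
For threshold devices with thresholds $\theta_1,\theta_2$ use the threshold
$\theta_1+\theta_2-1$. The result is a cross.
\end{proof}

\subsection{Patterns}

We shall replace every site by a tiny copy of one fixed configuration. The
configuration is drawn in a model plane with coordinates $(u,v)$ and is made of
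two types of \emph{blocks}. A \emph{line block} is a function $au+bv-c$, where
$(a,b)$ is a direction and $c$ is real. A \emph{corner} is a pair of functions
$(u-\alpha,\ v-\beta)$.

A \emph{pattern} is a list of blocks together with a threshold function or a
formula, according to the chosen kind. There is one variable for each line block
and there are two for each corner. In a formula every variable occurs exactly
once, and the two variables of a corner must occur as a subformula $x\vee x'$.
Critical points of a pattern are defined as for devices.

Let $P$ be a site set, $Q$ a finite set in the model plane, and $\delta>0$. For
$p\in P$ and $q\in Q$ let $p_q$ be the point with
\[
 u_p(p_q)=\delta\,u(q),\qquad v_p(p_q)=\delta\,v(q).
\]
Given a pattern $\Pi$, we build a device $\Pi_\delta$ as follows.
\begin{itemize}
\item A line block $au+bv-c$ is replaced by a copy of an $(a,b)$-guide for $P$,
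with $\delta c$ subtracted from all its forms.
\item A corner $(u-\alpha,v-\beta)$ is replaced by a copy of a cross for $P$, with
$\delta\alpha$ subtracted from its red forms and $\delta\beta$ from its blue forms.
\end{itemize}
For formula devices we substitute the formulas of these copies for the blocks. For
threshold devices we use the threshold $\theta_\Pi+\sum_B(\theta_B-1)$, where
$\theta_\Pi$ is the threshold of $\Pi$ and $\theta_B$ is that of the device
replacing the block $B$.

\begin{lemma}\label{lem:transfer}
For all sufficiently small $\delta>0$ the points $p_q$ are distinct, and the
following holds for all $p\in P$ and $q\in Q$. The forms of $\Pi_\delta$ that
vanish at $p_q$ are exactly the forms $au_p+bv_p-\delta c$, one for each function
$au+bv-c$ of $\Pi$ that vanishes at $q$. If $q$ is critical for $\Pi$, then $p_q$
is critical for $\Pi_\delta$.
\end{lemma}
\begin{proof}
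We have $p_q\to p$ as $\delta\to0$, which gives distinctness. Consider a form of
one of the guides or crosses that does not vanish at $p$. For small $\delta$, its
shifted copy has the same sign at $p_q$ as the original has at $p$. Fix the
variables of all these forms accordingly.

The other forms of $\Pi_\delta$ are in bijection with the functions of $\Pi$. The
function $au+bv-c$ corresponds to $au_p+bv_p-\delta c$, whose value at $p_q$ is
$\delta\,(au(q)+bv(q)-c)$. So corresponding functions have equal signs.

Since $p$ is critical for every guide and cross used, each substituted formula
has been reduced to the variable of its line block or to the disjunction of the
two variables of its corner. In the threshold case, the device replacing $B$ has
exactly $\theta_B-1$ variables fixed to $1$. In both cases the Boolean function of
$\Pi_\delta$ has been reduced to that of $\Pi$.
\end{proof}

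To turn the points $p_q$ into sites, we give each $q\in Q$ a \emph{frame}
$(F_q,F'_q)$ of two linearly independent directions. The two forms of the site
$p_q$ are then
\[
 F_q(u_p,v_p)-\delta F_q(q)\qquad\text{and}\qquad F'_q(u_p,v_p)-\delta F'_q(q).
\]
We denote the resulting site set by $PQ$. Suppose that every $q\in Q$ is critical
for $\Pi$, and that the only function of $\Pi$ vanishing at $q$ has linear part
$aF_q+bF'_q$. Then Lemma~\ref{lem:transfer} shows that $\Pi_\delta$ is an
$(a,b)$-guide for $PQ$. Crosses for $PQ$ are obtained in the same way.

We always insert guides and crosses of minimum size. One value of $\delta$ serves
finitely many patterns at once. For this reason the lemmas of the next two
sections contain an arbitrary \emph{cutoff} $\bar H$ on the heights considered.

\subsection{Chains}

A sequence $q_1,\dots,q_t$ in the model plane is a \emph{chain} if $u$ strictly
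increases and $v$ strictly decreases along it.

\begin{lemma}\label{lem:copy}
Let $Q$ be a chain of $t$ points, each with the frame $(u,v)$. If $P$ has a cross
of size $n_0$, then for small $\delta$ the site set $PQ$ has a cross of size
$tn_0$.
\end{lemma}
\begin{proof}
Use the corners $(u-u(q_j),\,v-v(q_j))$ for $j=1,\dots,t$. At $q_i$ both functions
of corner $i$ vanish, and every other corner has one positive and one negative
function. Hence $q_i$ is critical for the conjunction of the corners, and also for
the threshold $t$. Apply Lemma~\ref{lem:transfer} and keep the colors of the
inserted crosses.
\end{proof}

The next lemma allows one line to be used at many points of a chain.

\begin{lemma}\label{lem:select}
Let $q_1,\dots,q_t$ be a chain and $\LL$ a set of line blocks. Suppose that exactly
one member of $\LL$ vanishes at each $q_i$, and that every member vanishes at some
$q_i$. Let $n_i$ be the number of members that are positive at $q_i$, and put
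$V=\sum_{i<t}|n_{i+1}-n_i|$. Then there is a pattern, consisting of $\LL$ and at
most $\max\{2t,V\}$ corners, for which every $q_i$ is critical and no function of
a corner vanishes at any $q_i$.
\end{lemma}
\begin{proof}
For $0\le i\le t$ choose $\alpha_i$ and $\beta_i$ such that
\begin{align*}
 u-\alpha_i&\ \text{ is negative at }q_1,\dots,q_i\text{ and positive at }q_{i+1},\dots,q_t,\\
 v-\beta_i&\ \text{ is positive at }q_1,\dots,q_i\text{ and negative at }q_{i+1},\dots,q_t.
\end{align*}

\emph{Threshold devices.} For each $i<t$ do the following. If $n_{i+1}<n_i$, add
$n_i-n_{i+1}$ copies of the corner $(u-\alpha_i,v-\beta_0)$. Each of them has no
positive function at $q_1,\dots,q_i$ and one at the later points. If
$n_{i+1}>n_i$, add $n_{i+1}-n_i$ copies of $(u-\alpha_t,v-\beta_i)$. Each of them
has one positive function at $q_1,\dots,q_i$ and none at the later points. After
these $V$ corners are added, the number of positive functions is the same at all
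points of the chain. Take this number plus one as the threshold.

\emph{Formula devices.} The corner $(u-\alpha_j,v-\beta_{i-1})$ is false at
$q_i,\dots,q_j$ and true at the other points of the chain. For $\ell\in\LL$, take
one such corner for every maximal run $q_i,\dots,q_j$ of points at which $\ell$
does not vanish, and form the conjunction of $\ell$ with these corners. The
formula of the pattern is the disjunction of these conjunctions over all
$\ell\in\LL$. At $q_i$, the conjunction of the member vanishing there reduces to
its variable, and all other conjunctions are false. A member that vanishes at
$x\ge1$ points needs at most $x+1\le2x$ corners, so at most $2t$ corners are used.
\end{proof}

\section{Two operations on site sets}\label{sec:operations}

\subsection{Doubling}

The first operation is T\'oth's step \cite{Toth}, stated so that it applies to
both kinds of devices.

\begin{lemma}\label{lem:double}
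For every site set $P$ and all positive integers $k,\bar H$ there is a site set
$P'$ with $|P'|=2k|P|$ such that
\[
 \chi(P')\le\frac{\chi(P)}2+\frac{\gamma(P,2)}{2k}
 \qquad\text{and}\qquad
 \gamma(P',H)\le5\gamma(P,2H)\quad\text{for }H\le\bar H.
\]
\end{lemma}
\begin{proof}
Let $Q$ be the chain $q_i=(i,-i)$, $i=1,\dots,2k$, which lies on the line $u+v=0$.
Give $q_i$ the frame $(u,u+v)$ if $i$ is even and $(v,u+v)$ if $i$ is odd. Put
$P'=PQ$.

Consider the pattern that consists of the line block $u+v$ and the corners
\[
 C_j=(u-2j,\ v+2j-1),\qquad j=1,\dots,k.
\]
At $q_{2j}$ the first function of $C_j$ vanishes and the second is negative. At
$q_{2j-1}$ the second vanishes and the first is negative. At every other point of
$Q$, one function of $C_j$ is positive and the other is negative. Thus every $q_i$
is critical for the threshold $k$, and also for the formula
$(C_1\wedge\dots\wedge C_k)\vee x$, where $x$ is the variable of $u+v$. Exactly
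two functions vanish at $q_i$, and their linear parts form the frame of $q_i$.

Apply Lemma~\ref{lem:transfer}. Color all forms of the $k$ inserted crosses red,
and all forms of the inserted $(1,1)$-guide blue. This gives a cross for $P'$ of
size at most $(k\chi(P)+\gamma(P,2))|P|$, which proves the first inequality.

Now let $(a,b)$ have height at most $H$. An $(a,b)$-guide for $P'$ requires at
$q_i$ the direction $(a+b,b)$ if $i$ is even and $(b,a+b)$ if $i$ is odd. Both have
height at most $2H$. Let $\LL$ be the set of line blocks that vanish at the points
$q_i$ and have these directions. If $a=0$, then $\LL$ has a single member, which
vanishes on all of $Q$. If $a>0$, then $\LL$ has $2k$ members, each of which is
strictly monotone along $Q$ and so vanishes only at its own point. In both cases
Lemma~\ref{lem:select} applies with $V\le2k$ and uses at most $4k$ corners.
By Lemmas~\ref{lem:transfer} and~\ref{lem:twoguides},
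\[
 \gamma(P',H)\le\gamma(P,2H)+2\chi(P)\le5\gamma(P,2H).\qedhere
\]
\end{proof}

\begin{rem}
Start with one site and apply Lemma~\ref{lem:double} $j$ times, with $k=20^i$ in
the $i$-th step. This gives $2^{O(j^2)}$ sites and $\chi=O(2^{-j})$, which is a
bound of T\'oth's type. The growth of $k$ is needed because crosses become cheaper
while guides do not.
\end{rem}

\subsection{Grids}

The second operation brings the cost of all guides of small height close to the
cost of the cross, however expensive they were before.

\begin{lemma}\label{lem:grid}
For every site set $P$ and all positive integers $K\ge2$, $D$ and $\bar H$ there
is a site set $P'$ with $|P'|=K^{2D}|P|$ such that, for $H\le\bar H$,
\begin{align}
 \gamma(P',H)&\le5DK\,\gamma(P,3KH),\label{eq:far}\\
 \gamma(P',H)&\le(H/K)^D\,\gamma(P,3KH)+4H\chi(P)\qquad\text{if }H\le K/2.\label{eq:near}
\end{align}
\end{lemma}
\begin{proof}
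Introduce the directions
\[
 I=u+v,\qquad J=Ku+(K+1)v,
\]
so that $u=(K+1)I-J$ and $v=J-KI$. Let $Q$ be the set of the $K^2$ points with
$I,J\in\{0,\dots,K-1\}$. A \emph{column} is a subset of $Q$ with a fixed value of
$I$. Order $Q$ by increasing $I$, and within each column by decreasing $J$. A step
inside a column changes $(u,v)$ by $(1,-1)$. A step to the next column changes
$(I,J)$ by $(1,K-1)$, and hence $(u,v)$ by $(2,-1)$. So $Q$ is a chain.

Give every point of $Q$ the frame $(u,v)$. Put $P_0=P$ and $P_{i+1}=P_iQ$ for
$0\le i<D$, choosing a sufficiently small $\delta$ each time. By
Lemma~\ref{lem:copy} we have $\chi(P_i)\le\chi(P)$ for all $i$. Let $P'$ have the
same points as $P_D$, with the forms $u_p,v_p$ of each site replaced by
$I(u_p,v_p)$ and $J(u_p,v_p)$.

Fix a direction $(a,b)$ of height at most $H$ and put $f=aI+bJ$. An $(a,b)$-guide
for $P'$ is the same as a guide for $P_D$ in the direction $f$. In terms of $u$
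and $v$, this direction has height $2a+(2K+1)b\le3KH$. Let $g_i$ be the minimum
size of a guide for $P_i$ in the direction $f$, divided by $|P_i|$. Then
$g_0\le\gamma(P,3KH)$.

Let $\LL=\{f-c: c\in f(Q)\}$. The values of $f$ on $Q$ are integers between $0$ and
$H(K-1)$, and there are at most $K^2$ of them. Hence
\[
 |\LL|\le K\min\{H,K\}.
\]
Exactly one member of $\LL$ vanishes at each point of $Q$. The number of positive
members is monotone along each column. Its variation is therefore at most $|\LL|$
within each of the $K$ columns, and at most $|\LL|$ in each of the $K-1$ steps
between columns. So Lemma~\ref{lem:select} gives a pattern with at most
$2K^2\min\{H,K\}$ corners. Applying Lemma~\ref{lem:transfer} and dividing by
$|P_{i+1}|=K^2|P_i|$, we obtain
\[
 g_{i+1}\le\min\{H/K,1\}\,g_i+2\min\{H,K\}\,\chi(P).
\]
It follows that $g_D\le g_0+2DK\chi(P)$, and Lemma~\ref{lem:twoguides} gives
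\eqref{eq:far}. If $H\le K/2$, summing the geometric series gives
\eqref{eq:near}.
\end{proof}

The heights in Lemma~\ref{lem:grid} grow by the factor $3K$, independently of $D$.
Thus the first term in \eqref{eq:near} can be made very small by adding sites,
without any further increase of the heights. The recursion depends on this.

\section{The recursive construction}\label{sec:recursion}

We record the effect of a sequence of operations by three numbers: the growth $N$
of the number of sites, a bound $T$ on the growth of heights and of the cost of
guides, and the gain $G$ in the cost of the cross.

\begin{definition}
Let $N,T$ be positive integers and $G\ge1$. The triple $(N,T,G)$ is
\emph{achievable} if, for every site set $P$ and every cutoff $\bar H$, there is a
site set $P'$ with $|P'|=N|P|$ such that
\begin{align}
 \chi(P')&\le\frac{\chi(P)}{G}+\frac{\gamma(P,T)}{T^2},\label{eq:A1}\\
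 \gamma(P',H)&\le T\,\gamma(P,TH)\qquad\text{for }H\le\bar H.\label{eq:A2}
\end{align}
\end{definition}

\begin{lemma}\label{lem:base}
For every integer $T\ge5^8$, the triple $\bigl((2T^3)^8,\,T,\,256\bigr)$ is
achievable.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:double} eight times, with $k=T^3$ and cutoff $256\bar H$, to
obtain $P=P_0,P_1,\dots,P_8$. Iterating its second inequality gives
\[
 \gamma(P_8,H)\le5^8\gamma(P,256H)\le T\gamma(P,TH)\qquad\text{for }H\le\bar H,
\]
and also $\gamma(P_{i-1},2)\le5^{i-1}\gamma(P,256)$ for $1\le i\le8$. Its first
inequality now gives
\[
 \chi(P_8)\le\frac{\chi(P)}{256}+\sum_{i=1}^8\frac{5^{i-1}\gamma(P,256)}{2T^3}
 \le\frac{\chi(P)}{256}+\frac{\gamma(P,T)}{T^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:compose}
Let $s\ge2$ be an integer, and let $(N,T,G)$ be achievable with $144\le G\le T$ and
$T\ge60s$. Then
\[
 (N',T',G')=\bigl((T^{48s}N)^s,\ T^{4s},\ G^{s/2}\bigr)
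\]
is achievable.
\end{lemma}
\begin{proof}
Put $K=T^2$, $D=12s$ and $P_0=P$. For $i=1,\dots,s$, apply Lemma~\ref{lem:grid} to
$P_{i-1}$ to obtain a site set $R_i$. Then apply the achievability of $(N,T,G)$ to
$R_i$ to obtain $P_i$. All steps use the cutoff $T'\bar H$. We show that $P'=P_s$
has the required properties. Clearly $|P_s|=(K^{2D}N)^s|P|=N'|P|$.

By \eqref{eq:A2}, \eqref{eq:far} and $5D\le T$, we have
\begin{equation}\label{eq:step}
 \gamma(P_i,H)\le T\gamma(R_i,TH)\le5DT^3\gamma(P_{i-1},3T^3H)
 \le T^4\gamma(P_{i-1},T^4H)
\end{equation}
for $H\le T^{4(s-i)}\bar H$. Iterating \eqref{eq:step} gives
$\gamma(P_s,H)\le T'\gamma(P,T'H)$ for $H\le\bar H$. This is \eqref{eq:A2} for the
new triple. The same iteration gives, for $1\le i\le s$,
\[
 \gamma(P_{i-1},T^4)\le T^{4(i-1)}\gamma(P,T^{4i})\le T'\gamma(P,T').
\]

Put $\eta=\gamma(P,T')/(T')^2$, and let $H\le T$. Then $H\le K/2$, $3KH\le T^4$
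and $(H/K)^D\le T^{-12s}=(T')^{-3}$. So \eqref{eq:near} and the last inequality
yield
\[
 \gamma(R_i,H)\le\eta+4H\chi(P_{i-1}).
\]
In particular $\chi(R_i)\le2\eta+8\chi(P_{i-1})$ by Lemma~\ref{lem:twoguides}.
Using \eqref{eq:A1} and $G\le T$, we get
\[
 \chi(P_i)\le\frac{2\eta+8\chi(P_{i-1})}{G}+\frac{\eta+4T\chi(P_{i-1})}{T^2}
 \le\frac{12}{G}\,\chi(P_{i-1})+\frac{3\eta}{G}.
\]
Since $G\ge144$, we have $12/G\le G^{-1/2}\le1/12$. Therefore
\[
 \chi(P_s)\le G^{-s/2}\chi(P)+\frac{3\eta}{G}\cdot\frac{12}{11}
 \le\frac{\chi(P)}{G'}+\eta,
\]
which is \eqref{eq:A1} for the new triple.
\end{proof}

A \emph{vertex} of a device is a critical point at which exactly two forms vanish,
with different zero lines. Every site of a cross is a vertex of it.

\begin{theorem}\label{thm:device}
For every sufficiently large $n$ there are a threshold device and a formula
device, each of size at most $n/2$ and with at least $20\,n^{1+\eps(n)}$ vertices.
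\end{theorem}
\begin{proof}
Put $L=\log\log n$, $d=\lfloor\sqrt L\rfloor-2$ and $s=2^d$. We may assume
$d\ge5$, so that $2^s\ge\max\{5^8,60s\}$. Start with the triple of
Lemma~\ref{lem:base} for $T=2^s$, and apply Lemma~\ref{lem:compose} $d$ times with
this value of $s$. The hypotheses $144\le G\le T$ and $T\ge60s$ are preserved. So
is the inequality $N\le T^{16s}$: it holds initially because
$(2T^3)^8\le T^{32}$, and it implies $N'\le T^{64s^2}=(T')^{16s}$. The final triple
$(N,T,G)$ therefore satisfies
\[
 \log N\le16s\cdot s\,(4s)^d=2^{(d+2)^2},\qquad
 \log G=8\,(s/2)^d=2^{d^2-d+3}.
\]
As $(d+2)^2\le L$, we have $N\le n$. As $L<(d+3)^2$ and $d\le\sqrt L-2$, we have
\[
 d^2-d+3>L-7d-6\ge L-7\sqrt L+8 .
\]
Hence $G\ge n^{256\eps(n)}$.

Let $P$ consist of one site. Then $\chi(P)=2$ and $\gamma(P,H)=1$ for all $H$. By
\eqref{eq:A1} there is a site set $P'$ with $N$ sites and
$\chi(P')\le2/G+1/T^2\le3/G$. It has a cross of size $n_0\le3N/G\le n/2$. Apply
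Lemma~\ref{lem:copy} with a chain of $\lfloor n/(2n_0)\rfloor\ge n/(4n_0)$ points.
The result is a cross of size at most $n/2$ with at least
\[
 \frac{n}{4n_0}\,N\ge\frac{nG}{12}\ge\frac{n^{1+256\eps(n)}}{12}
\]
sites. Since $n^{\eps(n)}\to\infty$, this is at least $20\,n^{1+\eps(n)}$ for
large $n$.
\end{proof}

\section{Uniform and graphic matroids}\label{sec:matroids}

We now read each form $\kappa\,(y-w_e(\lambda))$ of a device as an element $e$
with cost $w_e(\lambda)$. Different vertices of a device have different
$\lambda$-coordinates. Indeed, at a point directly above a critical point $p$, all
forms that are nonnegative at $p$ are positive. By monotonicity $\Phi$ reduces to
the constant $1$ there, so that point is not critical.

To cover all ranks and all edge densities, we run several copies of an instance
one after another. This is a standard technique; compare \cite{Toth} and the
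packing argument in \cite{Epp23}.

\begin{lemma}\label{lem:concat}
Let $w_e$, $e\in E$, be affine functions and let $t\ge1$. For $i=1,\dots,t$ and
$0<\eta<1/2$ put
\[
 W_{i,e}(\lambda)=i^2-2i\lambda+\eta^2w_e\bigl((\lambda-i)/\eta\bigr).
\]
If $\eta$ is sufficiently small, then $W_{i,e}(\lambda)<W_{j,e'}(\lambda)$ for all
$e,e'\in E$, $j\ne i$ and $\lambda\in[i-\eta,i+\eta]$.
\end{lemma}
\begin{proof}
On this interval,
$(j^2-2j\lambda)-(i^2-2i\lambda)=(j-\lambda)^2-(i-\lambda)^2\ge1-2\eta$. The
remaining terms are $O(\eta)$, uniformly for $0\le\lambda\le t+1$.
\end{proof}

On $[i-\eta,i+\eta]$ the $i$-th copy is the original instance on $[-1,1]$, up to
rescaling and adding one affine function to all costs. Before using the lemma we
rescale $\lambda$ so that all vertices under consideration have $|\lambda|<1$.

\subsection{Uniform matroids}

\begin{theorem}\label{thm:uniform}
\
\begin{enumerate}
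\item For every sufficiently large even $n$ there is a set of $n$ points in
general position in the plane with at least $n^{1+\eps(n)}$ halving lines.
\item For every sufficiently large $k$ and every $n\ge2k$ there is an instance over
the bases of $\umat{n}{k}$ with parametric complexity at least $n\,k^{\eps(k)}$,
and a set of $n$ points in general position with at least $n\,k^{\eps(k)}$
$k$-sets.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Take the threshold device of Theorem~\ref{thm:device}. The same number of its
lines passes below each vertex, and it has at most $n/2$ lines. Add horizontal
lines below and above all vertices, so that there are $n$ lines in total and
exactly $n/2-1$ of them pass below each vertex.

At a vertex two lines cross, and all other lines miss it. These properties persist
under a small perturbation of the lines $y=c_e+\lambda a_e$. We may therefore
assume that the points $(a_e,c_e)$ are distinct and in general position. A vertex
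$(\lambda,y)$ gives the line $\{(a,c):c+\lambda a=y\}$. It contains two of these
points and has $n/2-1$ of them on each side. Different vertices give different
lines.

(2) Apply Theorem~\ref{thm:device} with $k$ in place of $n$. Add horizontal lines
as above, so that there are $2k$ lines and $k-1$ of them pass below each vertex.
Apply Lemma~\ref{lem:concat} with $t=\lfloor n/(2k)\rfloor\ge n/(4k)$, and add
$n-2kt$ sufficiently high horizontal lines. The resulting $n$ lines have at least
\[
 20\,t\,k^{1+\eps(k)}\ge n\,k^{\eps(k)}
\]
crossings of exactly two lines with exactly $k-1$ lines below. As in (1), we may
assume general position.

Near the $\lambda$-coordinate of such a crossing, $z(\lambda)$ is an affine
function plus the minimum of the two crossing lines. So each crossing gives a
different breakpoint. At a generic $\lambda$ in a linear piece of $z$, the $k$
cheapest elements are strictly cheaper than all others and thus form a $k$-set.
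Different pieces have different slopes, and hence give different $k$-sets.
\end{proof}

\subsection{Graphic matroids}

We use the packing theorem of Sauer and Spencer \cite{SS}: if two simple graphs on
$n$ vertices have maximum degrees $\Delta_1$ and $\Delta_2$ with
$2\Delta_1\Delta_2<n$, then $K_n$ contains edge-disjoint copies of them.

\begin{theorem}\label{thm:graphic}
Let $n$ be sufficiently large.
\begin{enumerate}
\item There is a simple series-parallel graph with at most $n$ edges, and with
affine edge costs, for which the minimum spanning tree problem has parametric
complexity at least $n^{1+\eps(n)}$.
\item For $2n\le m\le\binom n2$ there is a simple connected graph with $n$ vertices
and at most $m$ edges, and with affine edge costs, for which the parametric
complexity is at least $m\,n^{\eps(n)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the formula device of Theorem~\ref{thm:device}. Turn its formula into a
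two-terminal network $G_0$: a variable is an edge, $\wedge$ is series composition,
and $\vee$ is parallel composition. The formula is true if and only if the edges
whose variables equal $1$ connect the terminals. The network $G_0$ is a connected
loopless multigraph with at most $n/2$ edges.

Let $(\lambda,y)$ be a vertex of the device. Exactly two edges $e,e'$ have cost $y$
at $\lambda$. By criticality, the edges of cost less than $y$ do not connect the
terminals, but they do so after adding either $e$ or $e'$. Hence $e$ and $e'$ join
the same two components of the subgraph of cheaper edges. Kruskal's algorithm,
with the two possible orders of $e$ and $e'$, produces two minimum spanning trees
that differ exactly by exchanging these edges. Since $w_e$ and $w_{e'}$ have
different slopes, $\lambda$ is a breakpoint. Thus $G_0$ has at least
$20\,n^{1+\eps(n)}$ breakpoints, and we may assume that those just found lie in
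$(-1,1)$.

Call a new edge \emph{light} if it has a constant cost below all costs of $G_0$ on
$[-1,1]$. Suppose that the light edges of a graph form a forest whose contraction
gives $G_0$. Then they belong to every minimum spanning tree on $[-1,1]$, so the
breakpoints in $(-1,1)$ are those of $G_0$.

(1) Replace every edge of $G_0$ by a path consisting of that edge and a light edge.
The resulting graph is simple and series-parallel, and has at most $n$ edges.

(2) Replace each vertex of $G_0$ of degree $\Delta$ by a path of light edges on
$\Delta$ vertices, each of which receives one of the original edges. This gives at
most $n$ vertices. Extend one of these paths by further light edges until there
are exactly $n$ vertices. The resulting graph $G_1$ is simple and connected. It
has maximum degree at most $3$, and so at most $3n/2$ edges.

Put $t=\max\{1,\lfloor m/(9n)\rfloor\}$. Then $t\ge m/(18n)$, $3nt/2\le m$ and
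$18(t-1)<n$. The union of at most $t-1$ copies of $G_1$ has maximum degree at most
$3(t-1)$. Repeated use of the packing theorem therefore gives $t$ edge-disjoint
copies of $G_1$ on one set of $n$ vertices. Assign costs to their union by
Lemma~\ref{lem:concat}.

On $[i-\eta,i+\eta]$, the $i$-th copy is a connected spanning subgraph whose edges
are cheaper than all others. So it contains every minimum spanning tree, and the
breakpoints of $G_1$ in $(-1,1)$ reappear in this interval. In total there are at
least $20\,t\,n^{1+\eps(n)}\ge m\,n^{\eps(n)}$ breakpoints.
\end{proof}

\subsection{Several parameters}

For interaction matrices of rank $r$, the algorithm of \cite{LCP} works with $r$
parameters. The following bound limits what improved upper bounds can achieve in
that setting.

\begin{corollary}
For every $r\ge1$ and every sufficiently large $n$ there is a simple
series-parallel graph with at most $rn$ edges, and with costs affine in $r$
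parameters, for which the minimum spanning tree problem has parametric complexity
at least $n^{r(1+\eps(n))}$.
\end{corollary}
\begin{proof}
Compose $r$ copies of the graph of Theorem~\ref{thm:graphic}(1) in series, and let
the costs in the $i$-th copy depend only on $\lambda_i$. The optimal value is
$z(\lambda_1)+\dots+z(\lambda_r)$. Its regions of linearity are the products of
$r$ linear pieces of $z$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that the parametric complexity of uniform matroids and of graphic
matroids can exceed the number of elements by a factor
$\exp((\log n)^{1-o(1)})$. The construction uses only two operations: a doubling
step, and a grid step that lets the lines added by later doubling steps be shared.
It works in the same way for levels of arrangements and for series-parallel
networks.

The exponent $\eps(n)$ tends to zero because Lemma~\ref{lem:compose} multiplies
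$\log T$ by $4s$, while it multiplies $\log G$ only by $s/2$. A polynomial gap to
Dey's bounds remains, and we suggest the following questions.

\begin{enumerate}
\item Is there a constant $c>0$ such that threshold devices or formula devices of
size $n$ can have $n^{1+c}$ vertices?
\item Is the parametric complexity of minimum spanning trees in series-parallel
graphs with $n$ edges at most $n^{1+o(1)}$?
\item For $r\ge2$ parameters, can graphic matroids do substantially better than
the direct sum of $r$ one-parameter instances?
\end{enumerate}

\end{document}
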